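\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{The sharp integrability threshold for the global well-posedness of the $2$-D inhomogeneous incompressible Navier-Stokes system with large initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let the initial density of a plane incompressible viscous fluid be a measurable function with values in $[m,M]\subset(0,\infty)$, and set $p_*=2/\bigl(1-\frac4\pi\arctan\sqrt{m/M}\bigr)$. For $2\le p<p_*$, we prove that every solenoidal initial velocity in $L^2+L^p$, of any size and possibly of infinite energy, generates a unique global solution. The exponent is sharp. For $p>p_*$, smooth solutions exhibit norm inflation, and a fluid at rest with a smooth density admits infinitely many solutions in $C_t(L^p)$, some of which blow up in finite time.
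\end{abstract}

\section{Introduction}

This paper is concerned with the Navier-Stokes system for an incompressible fluid of variable density filling the plane:
\begin{equation}\label{INS}
\left\{\begin{array}{l}
\pa_t\rho+\dv(\rho u)=0,\qquad (t,x)\in\R_+\times\R^2,\\
\rho(\pa_tu+u\cdot\na u)-\Delta u+\na\Pi=0,\\
\dv u=0,\\
(\rho,u)|_{t=0}=(\rho_0,u_0).
\end{array}\right.
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the pressure $\Pi$. The viscosity is a constant, normalized to $1$. We only assume that the initial density is measurable and satisfies
\begin{equation}\label{mM}
0<m\le\rho_0\le M<\infty .
\end{equation}
Both the system and the kinetic energy are invariant under the scaling
\begin{equation}\label{scal}
(\rho,u)\longmapsto(\rho_\lambda,u_\lambda)(t,x)=\bigl(\rho(\lambda^2t,\lambda x),\ \lambda u(\lambda^2t,\lambda x)\bigr).
\end{equation}

Global weak solutions of finite energy go back to Kazhikhov \cite{KA}, and to Lions \cite{LP} in much greater generality. Global unique solvability for regular data is due to Ladyzhenskaya and Solonnikov \cite{LS} in bounded domains and to Danchin \cite{D04} in $\R^2$. Paicu, Zhang and Zhang \cite{PZZ} reduced the hypotheses to \eqref{mM} and $u_0\in H^s$, $s>0$. Abidi and Gui \cite{AG} reached large data in critical spaces, namely $u_0\in\dot B^0_{2,1}$ with $\rho_0^{-1}-1$ in a critical Besov space. After further progress in \cite{DW,D24}, Hao, Shao, Wei and Zhang \cite{HSWZ} proved uniqueness under the sole assumptions \eqref{mM} and $u_0\in L^2$, thereby answering a question of Lions; see also \v{S}kondri\'c \cite{S}. Their theorem has since been carried over to density patches \cite{V}, to bounded domains \cite{W} and to an anisotropic model \cite{AGZ}.

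All these large data results require finite energy. When the density is constant, this requirement is superfluous: the problem is globally well-posed in $L^p$ for every $p\in[2,\infty)$, see \cite{FJR,GP,GMS}. For variable density, the results of infinite energy known to us, such as \cite{DM}, need smallness or additional structure on the density. It is therefore natural to ask how far the large data theory extends under \eqref{mM} alone. We show that it extends strictly beyond the energy space, and that it stops at an explicit exponent determined by the density ratio. Set
\begin{equation}\label{alpha}
\alpha=\frac4\pi\arctan\sqrt{\frac mM}\in(0,1],\qquad p_*=\frac2{1-\alpha}\in(2,\infty].
\end{equation}

We write $\jb x=(1+|x|^2)^{1/2}$. For $\beta\in\R$, the space $L^2_\beta$ has the norm $\|f\|_\beta=\|\jb x^\beta f\|_{L^2}$. The norm of $L^q_\ul$ is the supremum of the $L^q$ norms over unit squares. For $0<\gamma<1$, let $X=X^\gamma$ be the space defined by the norm
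$$
\|f\|_X=\sup_{y\in\R^2}\bigl\|\jb{\cdot-y}^{-\gamma}f\bigr\|_{L^2},
$$
and let $X_0^\gamma$ be the closure in $X^\gamma$ of the smooth, compactly supported, solenoidal fields. By H\"older's inequality, $L^2+L^p\hookrightarrow X^\gamma$ when $0\le1-\frac2p<\gamma$. In that case $X_0^\gamma$ contains all solenoidal fields of $L^2+L^p$.

\begin{defi}\label{def}
A solution of \eqref{INS} on $[0,T]$ is a pair $(\rho,u)$, with $m\le\rho\le M$, $u\in L^\infty(0,T;L^2_{loc})$ and $\dv u=0$, which has the following two properties.

{\rm(a)} For all scalar $\phi$ and all solenoidal $\varphi$ in $C_c^\infty([0,T)\times\R^2)$,
\begin{gather*}
\iint\rho(\pa_t\phi+u\cdot\na\phi)+\int\rho_0\phi(0)=0,\\
\iint u\cdot\bigl(\rho(\pa_t\varphi+u\cdot\na\varphi)+\Delta\varphi\bigr)+\int\rho_0u_0\cdot\varphi(0)=0 .
\end{gather*}

{\rm(b)} For some $q\in(2,\infty]$, and $\bar q$ defined by $\frac1q+\frac1{\bar q}=\frac12$,
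$$
u\in L^{\bar q}_{loc}((0,T];L^q_\ul)\quad\hbox{and}\quad\lim_{\tau\to0}\int_\tau^{2\tau}\|u\|_{L^q_\ul}^{\bar q}\,dt=0 .
$$
\end{defi}

No energy inequality is imposed. Condition (b) holds for weak solutions of finite energy, with $q=4$. It also holds whenever $u\in L^\infty(0,T;L^p)$ for some $p>2$. With $\dot u=\pa_tu+u\cdot\na u$, we measure regularity by
$$
\cA_u(t)=\|u\|_X+t^{\frac12}\|\na u\|_X+t\|(\dot u,\na^2u,\na\Pi)\|_X+t^{\frac32}\|\na\dot u\|_X+t^{\frac12}\|u\|_{L^\infty}+t\|\na u\|_{L^\infty}.
$$

Our main results are the following two theorems.

\begin{thm}\label{thm1}
Let $\rho_0$ satisfy \eqref{mM} and let $u_0\in X_0^\gamma$ for some $\gamma\in(0,\alpha)$. In particular, $u_0$ may be any solenoidal field in $L^2+L^p$ with $2\le p<p_*$. Then \eqref{INS} has a global solution such that
$$
u\in C([0,\infty);X^\gamma),\qquad u(0)=u_0,\qquad \cA_u\in L^\infty_{loc}([0,\infty)).
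$$
It coincides on $[0,T]$ with every solution which has the same data and whose velocity lies in $L^\infty(0,T;L^2_{-\gamma'})$ for some $\gamma'<\alpha$. Moreover, there are $\e_0,C>0$, depending only on $m,M,\gamma$, such that $\cA_u\le C\|u_0\|_X$ a.e.\ on $(0,1)$ whenever $\|u_0\|_X<\e_0$.
\end{thm}

\begin{thm}\label{thm2}
Let $m<M$ and $p_*<p<\infty$.

{\rm(i)} There is a ball $B$ such that, for every $\e>0$, some smooth finite energy solution of \eqref{INS}, \eqref{mM} with $u_0\in C_c^\infty$ satisfies
$$
\|u_0\|_{L^p}\le\e\quad\hbox{and}\quad\|u(t)\|_{L^2(B)}\ge\e^{-1}\quad\hbox{for some }t\in(0,\e).
$$

{\rm(ii)} There are a density $\rho_0$ satisfying \eqref{mM}, with bounded derivatives of all orders, and a smooth solenoidal field $U\in L^p\setminus L^2$ with the following property. For every $T\in(0,\infty]$ and every $c\in C^\infty([0,T))$ with $c(0)=0$, the system \eqref{INS} with $u_0=0$ has a solution on $[0,T)$ such that
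$$
u\in C([0,T);L^p),\qquad u-cU\in C([0,T);H^1),\qquad \na\Pi\in L^2_{loc}([0,T);L^2+L^p).
$$
Distinct functions $c$ give distinct solutions. If $T<\infty$ and $c(t)$ increases to $+\infty$ as $t\to T$, then $\limsup_{t\to T}\|u(t)\|_{L^p}=\infty$.
\end{thm}

\begin{rmk}
Thus uniqueness in $L^\infty(0,T;L^p)$ holds for $2<p<p_*$ and fails for $p>p_*$. For example, $p_*=6$ when $M=3m$. We have $p_*=\infty$ only when $m=M$, and $p_*\to2$ as $M/m\to\infty$. Among the spaces $L^p$ with $2\le p<\infty$, the energy space is therefore the only one in which \eqref{INS} is well-posed for all density ratios. For $u_0\in L^2$, existence and uniqueness in the energy class are those of \cite{HSWZ,S}.
\end{rmk}

\begin{rmk}
The endpoint $p=p_*$ is not settled here. Theorem \ref{thm1} places $u(t)$ in $X^\gamma$, and we do not claim that it remains in $L^p$. Our proof does not apply to a viscosity depending on the density, so it leaves the large data regularity problem for that more general system untouched.
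\end{rmk}

Let us describe the difficulties and the ideas of the proof.

The main obstacle is the pressure. It is determined by an elliptic operator with the rough coefficient $1/\rho$, which transmits information from infinity instantaneously and may amplify it by a power of the distance. The number $\alpha$ is the optimal H\"older exponent, found by Piccinini and Spagnolo \cite{PS}, for the equation $\dv(a\na\psi)=0$ with $m\le a\le M$. Their extremal checkerboard underlies Theorem \ref{thm2}, whose solutions in part (ii) are decaying analogues of the classical solutions $u=c(t)e_1$. Their estimate does not apply directly to \eqref{INS}, because the viscous term is as large as $\rho\pa_tu$ even far from the origin. We average across thin annuli, which makes the viscous contribution negligible. We then bound the work of the pressure by the isoperimetric inequality of a suitable normed plane. This bound is convex, so it survives the averaging with its sharp constant. The outcome is a maximal regularity estimate with weights $\jb x^\beta$, $|\beta|<\alpha$, for densities which are merely measurable in $(t,x)$ (Proposition \ref{MR}).

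The second obstacle is that this estimate lies one derivative above the energy. At the energy level, localization produces a pressure term containing a time derivative which the energy does not control. We avoid that level altogether: both the rough data and the difference of two solutions are estimated by duality, using the growing weights.

Several tools are borrowed. The use of an isoperimetric inequality to obtain a decay exponent goes back to Morrey \cite{Mo}. The splitting of large data into a small part and a part of finite energy is that of Calder\'on \cite{C} and of Gallagher and Planchon \cite{GP}. Time weighted estimates of $\dot u$ follow \cite{PZZ}, and linear superposition with frozen density and drift follows \cite{Z,D24}. Duality proofs of uniqueness appear in \cite{LM,HSWZ}. The difference of two densities is measured in a negative norm as in \cite{DW,HSWZ,S}.

Section 2 contains the linear theory, and Section 3 the a priori estimates for smooth solutions. Theorems \ref{thm1} and \ref{thm2} are proved in Sections 4 and 5. The classical facts that we use are collected in the Appendix.

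\medbreak\noindent{\bf Notations:} We set $\na^\perp=(-\pa_2,\pa_1)$, and $\PP$ is the Leray projector. The space $H^k_\beta$ consists of the functions whose derivatives of order at most $k$ lie in $L^2_\beta$. For an interval $I$, the space $E_\beta(I)$ consists of the solenoidal fields with finite norm
$$
\|v\|_{E_\beta(I)}=\|v\|_{L^\infty(I;H^1_\beta)}+\|v\|_{L^2(I;H^2_\beta)}+\|\pa_tv\|_{L^2(I;L^2_\beta)} .
$$
For a weight $W$, we put $\|f\|_W^2=\int W|f|^2$. A \emph{smooth solution} is one of those described in (A1) of the Appendix. Unless otherwise stated, $C$ depends only on $m$, $M$ and the exponents. Finally, $\eta$ is a fixed smooth radial function with values in $[0,1]$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$.

\section{Preliminaries}

We begin with a convex form of the inequality of Piccinini and Spagnolo.

\begin{lem}\label{circle}
There is a norm $N$ on $\R^2$ such that
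\begin{equation}\label{N1}
N(\xi,\zeta)^2\le a\xi^2+a^{-1}\zeta^2\qquad\hbox{for all }a\in[m,M],
\end{equation}
and such that, for all $2\pi$-periodic $h\in H^1$ and $\xi\in L^2$ with $\int_0^{2\pi}\xi=0$,
\begin{equation}\label{N2}
\Bigl|\int_0^{2\pi}h\,\xi\,d\theta\Bigr|\le\frac1{2\alpha}\int_0^{2\pi}N(\xi,h')^2\,d\theta .
\end{equation}
\end{lem}

\begin{proof}
Let $N$ be the norm dual to
$$
N^*(x,y)=\max_{m\le a\le M}(a^{-1}x^2+ay^2)^{\frac12}.
$$
Duality reverses inequalities between norms, so \eqref{N1} holds. By convexity in $a$, the maximum is attained at $a=m$ or $a=M$. Put $k=\sqrt{M/m}$. A diagonal map of determinant one transforms the unit ball of $N^*$ into the intersection of the ellipses $kx^2+y^2/k\le1$ and $x^2/k+ky^2\le1$. Its area is therefore
$$
8\cdot\frac12\int_0^{\pi/4}\frac{d\theta}{k\cos^2\theta+k^{-1}\sin^2\theta}=4\arctan\frac1k=\pi\alpha .
$$
Let $\Xi$ be a periodic primitive of $\xi$. The isoperimetric inequality (A4), applied to the closed curve $(\Xi,h)$, gives
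$$
\Bigl|\int_0^{2\pi}h\,\xi\,d\theta\Bigr|\le\frac1{4\pi\alpha}\Bigl(\int_0^{2\pi}N(\xi,h')\,d\theta\Bigr)^2 .
$$
The Cauchy-Schwarz inequality now yields \eqref{N2}.
\end{proof}

The next lemma bounds the work of the pressure across a thin annulus.

\begin{lem}\label{flux}
Let $0<\kappa\le1$, $R\ge1$ and $A=\{R<|x|<e^\kappa R\}$. Let $z\in L^2(\R^2)$ be solenoidal, and let $m\le\rho\le M$. Assume that
$$
\rho z+\na P=\na^\perp\omega+g\quad\hbox{in }A,
$$
with $P,\omega\in H^1(A)$ and $g\in L^2(A)$. Then
\begin{align*}
\Bigl|\int_AP\,z\cdot\frac x{|x|^2}\,dx\Bigr|\le{}&\frac{1+\kappa}{2\alpha}\int_A\rho|z|^2+\kappa\|\na P\|_{L^2(A)}\|z\|_{L^2(A)}\\
&+C_\kappa\bigl(\|g\|_{L^2(A)}^2+R^{-1}\|\omega\|_{H^1(A)}^2\bigr).
\end{align*}
\end{lem}

\begin{proof}
We use polar coordinates and the variable $s=\log r$, which ranges over an interval of length $\kappa$. A bar denotes the average in $s$. Put $\xi=rz_r$ and $\zeta=-r\rho z_\theta$. Since $dx=r^2ds\,d\theta$, we have
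$$
\int_A\rho|z|^2\,dx=\iint(\rho\xi^2+\rho^{-1}\zeta^2)\,ds\,d\theta,\qquad\pa_\theta P=\zeta+rg_\theta+\pa_s\omega .
$$
The integral to be estimated equals
$$
\iint P\xi\,ds\,d\theta=\kappa\int\overline P\,\overline\xi\,d\theta+\iint(P-\overline P)\xi\,ds\,d\theta .
$$
By Poincar\'e's inequality in $s$, the last term is at most $\kappa\|\na P\|_{L^2(A)}\|z\|_{L^2(A)}$ in absolute value.

The function $\overline\xi$ has mean zero, because $z$ is solenoidal in the whole plane. Lemma \ref{circle} and the triangle inequality for $N$ give
$$
\kappa\Bigl|\int\overline P\,\overline\xi\,d\theta\Bigr|\le\frac{1+\kappa}{2\alpha}\,\kappa\int N(\overline\xi,\overline\zeta)^2d\theta+C_\kappa\int\bigl(|\overline{rg_\theta}|^2+|\overline{\pa_s\omega}|^2\bigr)d\theta .
$$
By Jensen's inequality and \eqref{N1} with $a=\rho(x)$,
$$
\kappa\int N(\overline\xi,\overline\zeta)^2d\theta\le\int_A\rho|z|^2,\qquad\kappa\int|\overline{rg_\theta}|^2d\theta\le\|g\|_{L^2(A)}^2 .
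$$
Finally, $\kappa\,\overline{\pa_s\omega}=\omega(e^\kappa R,\theta)-\omega(R,\theta)$. The interval $(R,e^\kappa R)$ has length at least $\kappa$. The one-dimensional Sobolev inequality on it gives
$$
\int|\overline{\pa_s\omega}|^2d\theta\le C_\kappa\iint(|\omega|^2+|\pa_r\omega|^2)\,dr\,d\theta\le C_\kappa R^{-1}\|\omega\|_{H^1(A)}^2 .
$$
The lemma follows.
\end{proof}

We can now treat the linear system
\begin{equation}\label{lin}
\rho(\pa_tv+b\cdot\na v)-\Delta v+\na P=f,\qquad\dv v=0 .
\end{equation}
In this section, $\rho$ is any measurable function of $(t,x)$ with values in $[m,M]$. No relation between $\rho$ and $b$ is assumed.

\begin{prop}\label{MR}
Let $I=(t_1,t_2)$ have length at most $1$. Let $q\in(2,\infty]$, $b\in L^{\bar q}(I;L^q_\ul)$ and $f\in L^2(I;L^2)$. For each solenoidal $v(t_1)\in H^1$, the system \eqref{lin} has a unique solution $v\in E_0(I)$ with $\na P\in L^2(I;L^2)$. For $|\beta|<\alpha$, it satisfies
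\begin{equation}\label{MRest}
\|v\|_{E_\beta(I)}+\|\na P\|_{L^2(I;L^2_\beta)}\le C\exp\Bigl(C\int_I\|b\|_{L^q_\ul}^{\bar q}\,dt\Bigr)\bigl(\|v(t_1)\|_{H^1_\beta}+\|f\|_{L^2(I;L^2_\beta)}\bigr).
\end{equation}
\end{prop}

\begin{proof}
We first prove \eqref{MRest} for a solution $v\in E_0(I)$. Put $z=\pa_tv$, $\omega=\pa_1v_2-\pa_2v_1$ and $g=f-\rho b\cdot\na v$. By \eqref{prod1}, $g\in L^2(I;L^2)$. The equation reads $\rho z+\na P=\na^\perp\omega+g$.

Let $\kappa\in(0,1]$ and $R\ge1$ be parameters to be chosen. Let $n\ge1$ and $r_j=Re^{j\kappa}$. Define a continuous radial weight $W$ as follows:
\begin{itemize}
\item $W(r_j)=e^{2\beta\kappa j}$ for $0\le j\le n$;
\item $W$ is affine in $\log r$ on each annulus $A_j=\{r_j<r<r_{j+1}\}$, $0\le j<n$;
\item $W$ is constant for $r\le r_0$ and for $r\ge r_n$.
\end{itemize}
On $A_j$ we have
\begin{equation}\label{slope}
\na W=c_j\frac x{|x|^2},\qquad|c_j|\le2|\beta|e^{2\kappa}\min_{A_j}W .
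\end{equation}
Up to absolute factors, $W$ is a constant multiple of a truncation of $|x|^{2\beta}$. We have $\Delta v=\PP(\rho z-g)$ and $\na P=(1-\PP)(g-\rho z)$. Hence (A2) gives
\begin{equation}\label{CZ}
\|\na^2v\|_W+\|\na P\|_W\le C(\|z\|_W+\|g\|_W),
\end{equation}
with $C$ independent of $\kappa$, $R$ and $n$.

Multiply the equation by $Wz$ and integrate. Since $\na W$ has compact support and $z$ is orthogonal to $\na P$ in $L^2$, we obtain
\begin{equation}\label{wen}
\int W\rho|z|^2+\frac12\frac d{dt}\|\na v\|_W^2=\int P\,z\cdot\na W+\int Wg\cdot z-\int(\na W\cdot\na v)\cdot z .
\end{equation}
Apply Lemma \ref{flux} on each $A_j$, multiply by $|c_j|$ and sum. By \eqref{slope},
\begin{align*}
\Bigl|\int P\,z\cdot\na W\Bigr|\le{}&\frac{|\beta|}\alpha(1+\kappa)e^{2\kappa}\int W\rho|z|^2+C\kappa\|\na P\|_W\|z\|_W\\
&+C_\kappa\bigl(\|g\|_W^2+\|\na v\|_W^2+R^{-1}\|\na^2v\|_W^2\bigr).
\end{align*}
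We insert \eqref{CZ}, and choose first $\kappa$ small and then $R$ large, depending only on $m,M,\beta$. Since $|\beta|<\alpha$, the right-hand side is then at most
$$
\frac12\Bigl(1+\frac{|\beta|}\alpha\Bigr)\int W\rho|z|^2+C(\|g\|_W^2+\|\na v\|_W^2).
$$
Together with \eqref{CZ}, \eqref{wen} and $|\na W|\le CW$, this yields, for some $c>0$,
$$
\frac d{dt}\|(v,\na v)\|_W^2+c\|(\pa_tv,\na^2v,\na P)\|_W^2\le C\bigl(\|f\|_W^2+\|b\cdot\na v\|_W^2+\|(v,\na v)\|_W^2\bigr).
$$
By \eqref{prod1} and Young's inequality,
$$
C\|b\cdot\na v\|_W^2\le\frac c2\|\na^2v\|_W^2+C'\bigl(1+\|b\|_{L^q_\ul}^{\bar q}\bigr)\|\na v\|_W^2 .
$$
Gronwall's lemma gives the desired estimate with the weight $W$, uniformly in $n$. As $n\to\infty$, $W$ converges monotonically to a weight comparable to $\jb x^{2\beta}$. This proves \eqref{MRest}.

For $0\le\vartheta\le1$, consider the operators
$$
v\longmapsto\Bigl(\PP\bigl[((1-\vartheta)m+\vartheta\rho)(\pa_tv+\vartheta b\cdot\na v)\bigr]-\Delta v,\ v(t_1)\Bigr)
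$$
from $E_0(I)$ to the solenoidal part of $L^2(I;L^2)\times H^1$. They depend continuously on $\vartheta$ in operator norm. They are uniformly bounded from below, by \eqref{MRest} with $\beta=0$. The one with $\vartheta=0$ is a heat operator, hence is invertible. The method of continuity gives existence and uniqueness for $\vartheta=1$.
\end{proof}

For the adjoint problem, we allow the drift a small critical singularity at time zero.

\begin{prop}\label{adj}
Let $0<\gamma<\alpha$ and $q\in(2,\infty]$. There is $\delta>0$ with the following property. Let $0<t\le1$ and $\|F\|_{L^2(0,t;L^2_\gamma)}\le1$, and assume that
$$
\int_\tau^{2\tau}\|b\|_{L^q_\ul}^{\bar q}\,ds\le\delta\qquad\hbox{for }0<\tau\le t/2 .
$$
Then the backward problem
\begin{equation}\label{back}
\rho(\pa_s\varphi+b\cdot\na\varphi)+\Delta\varphi+\na P=F,\qquad\dv\varphi=0,\qquad\varphi(t)=0,
\end{equation}
has a solution $\varphi\in C([0,t];L^2_\gamma)$ such that, for $0<\tau<t$,
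\begin{equation}\label{backest}
\|\varphi\|_{E_\gamma(\tau,t)}+\|\na P\|_{L^2(\tau,t;L^2_\gamma)}\le C(t/\tau)^{\frac14},\qquad\|\varphi(\tau)\|_\gamma\le C\sqrt t .
\end{equation}
\end{prop}

\begin{proof}
Reverse time and apply Proposition \ref{MR} on each interval $(\tau,t)$. The exponential factor is at most $\exp(C\delta(1+\log_2(t/\tau)))$. This gives the first bound when $\delta$ is small. Summing over dyadic intervals, we get
$$
\int_0^t\|\pa_s\varphi\|_\gamma\,ds\le C\sum_{j\ge1}(2^{-j}t)^{\frac12}2^{\frac j4}\le C\sqrt t,
$$
which gives the remaining assertions.
\end{proof}

\section{The a priori estimates for the velocity field}

Throughout this section, $\gamma\in(0,\alpha)$ is fixed and $(\rho,u,\na\Pi)$ is a smooth solution of \eqref{INS}, \eqref{mM}. All our hypotheses are invariant under translations. An estimate in $L^2_{-\gamma}$ therefore holds with any center for the weight, and so yields the same estimate in $X$.

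For $f_\lambda(x)=\lambda f(\lambda x)$, we have
$$
\|f_\lambda\|_X^2=\sup_y\int|f(x)|^2\jb{(x-y)/\lambda}^{-2\gamma}\,dx .
$$
For fixed $\lambda$, this defines an equivalent norm on $X$. Moreover,
\begin{equation}\label{Xscal}
\|f_\lambda\|_X\le\|f\|_X\quad\hbox{and}\quad\|f_\lambda\|_X\le C\lambda^\gamma\|(f,\na f)\|_X\qquad\hbox{for }0<\lambda\le1 .
\end{equation}
To see the second inequality, bound the weight by $\lambda^{2\gamma}|x-y|^{-2\gamma}$. On $\{|x-y|\le1\}$, use H\"older's and Sobolev's inequalities, recalling that $\gamma<1$.

\begin{lem}\label{smooth}
There is $\delta_0\in(0,1]$ with the following property. Assume that $\sqrt t\,\|u(t)\|_{L^\infty}\le\delta_0$ on $[0,T]$, with $T\le1$. Let $v\in E_0(0,T)$ solve \eqref{lin} with $b=u$.

{\rm(i)} If $v(0)=0$ and $\|f\|_{L^2(0,t;L^2_{-\gamma})}\le K\sqrt t$ for all $t\le T$, then for all $t\le T$,
$$
t^{-\frac12}\|v(t)\|_{-\gamma}+\|v\|_{E_{-\gamma}(0,t)}+\|\na P\|_{L^2(0,t;L^2_{-\gamma})}\le CK\sqrt t .
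$$

{\rm(ii)} If $f=0$, then for all $t\le T$,
$$
\|v(t)\|_{-\gamma}+\sqrt t\,\|\na v(t)\|_{-\gamma}+t^{-\frac12}\bigl\|s\,(\pa_sv,\na^2v,\na P)\bigr\|_{L^2(0,t;L^2_{-\gamma})}\le C\|v(0)\|_{-\gamma}.
$$
\end{lem}

\begin{proof}
(i) Let $Z=\sup_{t\le T}t^{-1/2}\|v\|_{E_{-\gamma}(0,t)}$. It is finite by Proposition \ref{MR}, because $u$ is bounded. At each time we have $\|u\cdot\na v\|_{-\gamma}\le\delta_0Z$. Move the drift term to the right-hand side and apply Proposition \ref{MR} with $b=0$. This gives
$$
\|v\|_{E_{-\gamma}(0,t)}+\|\na P\|_{L^2(0,t;L^2_{-\gamma})}\le C(K+\delta_0Z)\sqrt t .
$$
Hence $Z\le CK$ if $\delta_0$ is small. The bound on $v(t)$ follows by integrating $\pa_tv$.

(ii) Let $\varphi$ be given by Proposition \ref{adj} with $b=u$ and $q=\infty$. Since $\rho$ is transported by $u$, we have $\frac d{ds}\int\rho v\cdot\varphi=\int v\cdot F$. Therefore
$$
\Bigl|\int_0^t\!\!\int v\cdot F\Bigr|=\Bigl|\int\rho_0v(0)\cdot\varphi(0)\Bigr|\le C\sqrt t\,\|v(0)\|_{-\gamma}.
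$$
Taking the supremum over $F$ gives $\|v\|_{L^2(0,t;L^2_{-\gamma})}\le C\sqrt t\,\|v(0)\|_{-\gamma}$. It remains to apply (i) to $tv$, which solves \eqref{lin} with right-hand side $\rho v$.
\end{proof}

This leads to the estimate for small data.

\begin{prop}\label{small}
There is $\e_0>0$ such that, if $\|u_0\|_X\le\e_0$, then
$$
\cA_u(t)\le C\|u_0\|_X\quad\hbox{and}\quad\sqrt t\,\|u(t)\|_{L^\infty}\le\delta_0\qquad\hbox{for }0<t\le1 .
$$
\end{prop}

\begin{proof}
Put $\e=\|u_0\|_X$. Assume that, for some $T\le1$,
\begin{equation}\label{boot}
\sqrt t\,\|u(t)\|_{L^\infty}+t\|\na u(t)\|_{L^\infty}\le\delta_0\qquad\hbox{on }[0,T].
\end{equation}
We shall deduce that $\cA_u\le C\e$ on $(0,T]$. The left-hand side of \eqref{boot} is continuous and vanishes at $t=0$. The proposition will then follow by a continuity argument, with $C\e_0\le\delta_0/2$.

Lemma \ref{smooth}(ii), applied to $u$ itself, and the momentum equation give
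\begin{equation}\label{lev1}
\|u(t)\|_{-\gamma}+\sqrt t\,\|\na u(t)\|_{-\gamma}+t^{-\frac12}\bigl\|s\,(\pa_su,\dot u,\na^2u,\na\Pi)\bigr\|_{L^2(0,t;L^2_{-\gamma})}\le C\e .
\end{equation}
Write $\dot u=z+G$, where $z=\PP\dot u$ and $G=(1-\PP)(u\cdot\na u)$. Since $\dv u=0$,
$$
\na G=\na^2\Delta^{-1}(\pa_iu_j\pa_ju_i),\qquad\pa_tG=2(1-\PP)(\pa_tu\cdot\na u).
$$
By (A2), \eqref{boot} and \eqref{lev1}, we get
\begin{equation}\label{G}
t\|G\|_{-\gamma}+t^{\frac32}\|\na G\|_{-\gamma}\le C\e,\qquad t\|\pa_tG\|_{-\gamma}\le C\|\pa_tu\|_{-\gamma}.
\end{equation}
Apply $\pa_t+u\cdot\na$ to the momentum equation. As $\Delta G$ is a gradient, $z$ solves \eqref{lin} with $b=u$ and
$$
f=-\Delta u\cdot\na u-2\,\pa_ju\cdot\na\pa_ju+\na u_j\,\pa_j\Pi-\rho(\pa_tG+u\cdot\na G).
$$
By \eqref{boot} and \eqref{G},
$$
t^2\|f\|_{-\gamma}\le Ct\|(\pa_tu,\na^2u,\na\Pi)\|_{-\gamma}+C\e .
$$
The field $t^2z$ solves \eqref{lin} with right-hand side $2t\rho z+t^2f$. By \eqref{lev1} and (A2), this has norm at most $C\e\sqrt t$ in $L^2(0,t;L^2_{-\gamma})$. Lemma \ref{smooth}(i) and \eqref{G} now give
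$$
t\|\dot u(t)\|_X+t^{\frac32}\|\na\dot u(t)\|_X\le C\e .
$$
By (A2) and the momentum equation, we also have $t\|(\na^2u,\na\Pi)\|_X\le C\e$.

Finally, apply the interior estimate (A3) to $-\Delta u+\na\Pi=-\rho\dot u$ on balls of radius $\sqrt t$. Together with Sobolev's inequality for $\dot u$, it gives
$$
\sqrt t\,\|u\|_{L^\infty}+t\|\na u\|_{L^\infty}\le C\bigl\|(u,\sqrt t\,\na u,t\dot u,t^{\frac32}\na\dot u)\bigr\|_{L^2_\ul}\le C\e .
$$
This proves that $\cA_u\le C\e$ on $(0,T]$.
\end{proof}

We next add a perturbation whose energy is finite but arbitrarily large.

\begin{prop}\label{large}
There is $\e_1>0$ with the following property. If $u_0=v_0+w_0$, where $v_0,w_0\in H^\infty$ are solenoidal and $\|(v_0,\na v_0)\|_X\le\e_1$, then
$$
\|u\|_{L^4(0,1;L^4_\ul)}\le C(1+\|w_0\|_{L^2}).
$$
\end{prop}

\begin{proof}
Let $(\sigma,v)$ be the smooth solution with data $(\rho_0,v_0)$, and put $\dot v=\pa_tv+v\cdot\na v$. For $t\in(0,1]$, tile the plane by squares $Q$ of side $\sqrt t$, and set
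$$
|h|_Q=\|h\|_{L^2(3Q)}+\sqrt t\,\|\na h\|_{L^2(3Q)} .
$$
Apply Proposition \ref{small} to $(\sigma_\lambda,v_\lambda)$ with $\lambda=\sqrt t$, and use \eqref{Xscal}. We obtain
\begin{equation}\label{sub}
\sqrt t\,\|v(t)\|_{L^\infty}+t\|\na v(t)\|_{L^\infty}+t\sup_Q|\dot v(t)|_Q\le C\e_1t^{\frac\gamma2}.
\end{equation}
Also $\|v(t)\|_X\le C\e_1$. Hence $\|v(t)\|_{L^4_\ul}^4\le Ct^{\gamma-1}$, which is integrable on $(0,1)$.

Put $w=u-v$ and $\mathcal E=\|w\|_{L^\infty(0,1;L^2)}+\|\na w\|_{L^2(0,1;L^2)}$. By Ladyzhenskaya's inequality, it suffices to prove that $\mathcal E\le C\|w_0\|_{L^2}$. Subtracting the two momentum equations gives
\begin{equation}\label{rel}
\frac12\frac d{dt}\int\rho|w|^2+\int|\na w|^2=-\int\rho(w\cdot\na v)\cdot w-\int(\rho-\sigma)\,\dot v\cdot w .
\end{equation}
By \eqref{sub}, the time integral of the first term on the right is at most $C\e_1\mathcal E^2$.

For the second term, fix $t$. Let $Y_s(x)$ be the position at time $t$ of the trajectory of $v$ which passes through $x$ at time $s\le t$. The map $Y_s$ preserves the measure. By \eqref{sub}, $|\na Y_s|\le C$, and $|Y_s(x)-x|\le\sqrt t$ if $\e_1$ is small. From
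$$
\pa_s(\rho-\sigma)+\dv((\rho-\sigma)v)=-\dv(\rho w)
$$
we deduce, for a function $g$ of $x$,
\begin{equation}\label{dens}
\frac d{ds}\int(\rho-\sigma)(s)\,g\circ Y_s=\int(\rho w)(s)\cdot\na(g\circ Y_s).
\end{equation}
Since $Y_s^{-1}(Q)\subset3Q$, it follows that
$$
\Bigl|\int(\rho-\sigma)(t)\,g\Bigr|\le C\int_0^t\sum_Q\|w(s)\|_{L^4(3Q)}\|\na g\|_{L^{4/3}(Q)}\,ds .
$$
We take $g=(\dot v\cdot w)(t)$. Sobolev's inequality $\|h\|_{L^4(3Q)}\le Ct^{-1/4}|h|_Q$ gives
$$
\|\na g\|_{L^{4/3}(Q)}\le Ct^{-\frac34}|\dot v(t)|_Q\,|w(t)|_Q .
$$
Using \eqref{sub} and the Cauchy-Schwarz inequality in $Q$, we obtain
\begin{align*}
\Bigl|\int(\rho-\sigma)\,\dot v\cdot w\Bigr|(t)&\le C\e_1t^{\frac\gamma2-2}\bigl(\|w(t)\|_{L^2}+\sqrt t\|\na w(t)\|_{L^2}\bigr)\int_0^t\bigl(\|w\|_{L^2}+\sqrt t\|\na w\|_{L^2}\bigr)ds\\
&\le C\e_1\mathcal E\,t^{\frac\gamma2-1}\bigl(\mathcal E+\sqrt t\,\|\na w(t)\|_{L^2}\bigr).
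\end{align*}
The integral of this over $(0,1)$ is at most $C\e_1\mathcal E^2$. Thus \eqref{rel} gives $\mathcal E^2\le C\|w_0\|_{L^2}^2+C\e_1\mathcal E^2$, and we conclude by taking $\e_1$ small.
\end{proof}

\section{The proof of Theorem \ref{thm1}}

\begin{proof}[Proof of Theorem \ref{thm1}]
Existence and uniqueness are treated in turn.

\smallskip\noindent{\bf Step 1.} Existence.

\smallskip
Choose smooth, compactly supported, solenoidal fields $u_0^n$ converging to $u_0$ in $X$. Choose smooth densities $\rho_0^n$ satisfying \eqref{mM}, constant outside compact sets, and converging to $\rho_0$ a.e. Let $(\rho^n,u^n)$ be the corresponding smooth solutions. We claim that
\begin{equation}\label{unif}
\sup_n\sup_{0<t\le T}\cA_{u^n}(t)<\infty\qquad\hbox{for every }T<\infty .
\end{equation}
The scaling \eqref{scal} preserves our hypotheses and replaces the norm of $X$ by an equivalent one. It therefore suffices to consider $T=1$.

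We first treat short times. By \eqref{Xscal} and the convergence of $u_0^n$ in $X$,
\begin{equation}\label{vanish}
\lim_{\lambda\to0}\ \sup_n\|(u_0^n)_\lambda\|_X=0 .
\end{equation}
Proposition \ref{small}, applied after scaling, provides $t_0\in(0,1)$ independent of $n$ such that $\cA_{u^n}$ is bounded on $(0,t_0]$ uniformly in $n$, and $\sqrt t\,\|u^n(t)\|_{L^\infty}\le\delta_0$ on this interval.

Fix an index $k$, and write $u^n=u'+u''$ on $[0,t_0]$. Here $u'$ and $u''$ solve \eqref{lin} with $\rho=\rho^n$, $b=u^n$, $f=0$, and with initial values $u_0^k$ and $u_0^n-u_0^k$ respectively. Lemma \ref{smooth}(ii) gives
\begin{equation}\label{split1}
\|u''(t)\|_X+\sqrt t\,\|\na u''(t)\|_X\le C\|u_0^n-u_0^k\|_X .
\end{equation}
The field $u'-u_0^k$ solves \eqref{lin} with right-hand side $\Delta u_0^k-\rho^nu^n\cdot\na u_0^k$. The energy estimate gives
\begin{equation}\label{split2}
\|u'(t)-u_0^k\|_{L^2}\le C_k\sqrt t,
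\end{equation}
with $C_k$ independent of $n$.

By \eqref{split1}, we may fix $k$ so that $\|(u'',\na u'')(t_0)\|_X\le\e_1/2$ for all $n\ge k$. Let $w_0\in H^\infty$ be solenoidal and sufficiently close to $u'(t_0)$ in $H^1$, and put $v_0=u^n(t_0)-w_0$. Proposition \ref{large} and \eqref{split2} show that $u^n$ is bounded in $L^4(t_0,1;L^4_\ul)$ uniformly in $n$.

We next apply Proposition \ref{MR} on $(t_0,1)$, with $v=b=u^n$, $q=4$ and $\beta=-\gamma$. Together with the short time bound, it shows that $\|(u^n,\na u^n)(t)\|_X$ is bounded on $[t_0/2,1]$ uniformly in $n$. By \eqref{Xscal}, there is then $\lambda$ with $0<\lambda^2\le t_0/2$ such that $\|(u^n(t))_\lambda\|_X\le\e_0$ for all $n$ and all $t\in[t_0/2,1]$. Apply Proposition \ref{small}, after scaling, on each interval $[t-\lambda^2,t]$ with $t_0\le t\le1$. This proves \eqref{unif}.

For $t$ in a compact subset of $(0,\infty)$, the fields $u^n(t)$ are bounded in $W^{1,\infty}$ and the fields $\pa_tu^n(t)$ are bounded in $X$. A subsequence of $u^n$ thus converges locally uniformly on $(0,\infty)\times\R^2$ to a field $u$. By the bound in $L^\infty(0,T;X)$, it also converges in $L^2_{loc}([0,\infty)\times\R^2)$. We may assume that $\rho^n$ converges weakly-$*$ to some $\rho$. These convergences allow us to pass to the limit in Definition \ref{def}(a).

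The bound \eqref{unif} and the bounds of Proposition \ref{small} pass to the limit by lower semicontinuity. This gives the last assertion of the theorem. By \eqref{vanish}, it also gives
\begin{equation}\label{vanish2}
\lim_{\lambda\to0}\|\cA_{u_\lambda}\|_{L^\infty(0,1)}=0 .
\end{equation}
In particular, Definition \ref{def}(b) holds with $q=\infty$. The bound on $\pa_tu$ gives continuity in $X$ for $t>0$. Finally, \eqref{split1} and \eqref{split2} imply
$$
\|u(t)-u_0\|_X\le C\|u_0-u_0^k\|_X+C_k\sqrt t\qquad(0<t\le t_0)
$$
for every $k$. This gives continuity at $t=0$.

\smallskip\noindent{\bf Step 2.} Uniqueness.

\smallskip
We now write $(\sigma,v)$ for the solution just constructed. Let $(\rho,u)$ be another solution on $[0,T]$ with the same data and with $u\in L^\infty(0,T;L^2_{-\gamma'})$. After increasing $\gamma$ or $\gamma'$, we may assume that $\gamma'=\gamma$. Both densities have weakly-$*$ continuous representatives, equal to $\rho_0$ at $t=0$.

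Let $q$ be the exponent attached to $u$ by Definition \ref{def}(b). Let $\e\in(0,\frac12]$ be a small number, to be chosen in terms of $m,M,\gamma,q$. By \eqref{vanish2}, we may rescale both solutions and assume that, for some $t_1<\min(1,T)$ and a.e.\ $s\in(0,t_1)$,
\begin{equation}\label{vsmall}
\sqrt s\,\|v\|_{L^\infty}+s\|\na v\|_{L^\infty}+\bigl\|(\sqrt s\,\na v,\ s\dot v,\ s^{\frac32}\na\dot v)\bigr\|_{L^2_\ul}\le\e .
\end{equation}
Decreasing $t_1$, we may also assume that $b=u$ satisfies the hypothesis of Proposition \ref{adj} on $(0,t_1)$. Put
$$
w=u-v,\qquad D=\sup_{0<t\le t_1}t^{-\frac12}\|w\|_{L^2(0,t;L^2_{-\gamma})}<\infty .
$$
We shall prove that $D=0$.

\emph{The difference of the densities.} We claim that, for $0<s\le t_1$ and $g\in L^1\cap H^1_\gamma$,
\begin{equation}\label{drho}
\Bigl|\int(\rho-\sigma)(s)\,g\Bigr|\le CD\,s\,\|\na g\|_\gamma .
\end{equation}
By density, we may take $g\in C_c^\infty$. For $0<\tau\le s$, let $Y_\tau$ be the flow map of $v$ from time $\tau$ to time $s$. By \eqref{vsmall}, $|\na Y_\tau|\le(s/\tau)^{1/2}$ and $|Y_\tau(x)-x|\le1$. Hence
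$$
\|\na(g\circ Y_\tau)\|_\gamma\le C(s/\tau)^{\frac12}\|\na g\|_\gamma .
$$
Away from $\tau=0$, the function $g\circ Y_\tau$ is Lipschitz in $(\tau,x)$ and compactly supported in $x$, so the identity \eqref{dens} remains valid. The two continuity equations give
$$
\Bigl|\int(\rho-\sigma)(\tau)\,g\circ Y_\tau\Bigr|\le C\tau\|(u,v)\|_{L^\infty(0,t_1;L^2_{-\gamma})}\|\na(g\circ Y_\tau)\|_\gamma ,
$$
which tends to $0$ with $\tau$. The left-hand side of \eqref{drho} is thus at most
$$
C\|\na g\|_\gamma\int_0^s(s/\tau)^{\frac12}\|w(\tau)\|_{-\gamma}\,d\tau .
$$
Splitting this integral dyadically proves \eqref{drho}.

\emph{The duality identity.} Let $\varphi\in C_c^\infty((0,T)\times\R^2)$ be solenoidal. Test the continuity equation for $\rho$ with $v\cdot\varphi$, and use $\iint v\cdot\Delta\varphi=\iint\sigma\dot v\cdot\varphi$. Subtracting from the weak formulation for $u$, we get
\begin{equation}\label{diff}
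\iint w\cdot\bigl(\rho(\pa_s\varphi+u\cdot\na\varphi)+\Delta\varphi\bigr)=\iint\bigl(\rho\,w\cdot\na v+(\rho-\sigma)\dot v\bigr)\cdot\varphi .
\end{equation}
By Lemma \ref{dense} and \eqref{prod1}, this extends to all $\varphi\in E_\gamma(0,T)$ vanishing near $0$ and $T$.

Fix $t\le t_1$ and $F$ with $\|F\|_{L^2(0,t;L^2_\gamma)}\le1$. From now on, $\varphi$ is the solution of \eqref{back} with $b=u$, extended by zero for $s>t$. We test \eqref{diff} with $\zeta_\tau(s)\varphi$. Here $\zeta_\tau$ is continuous, vanishes for $s\le\tau$, equals $1$ for $s\ge2\tau$, and is affine in between. The adjoint pressure disappears by Lemma \ref{dense}.

The term containing $\zeta_\tau'$ is $\tau^{-1}\int_\tau^{2\tau}\!\int\rho w\cdot\varphi$, and it tends to zero with $\tau$. Indeed, $\rho w$ is bounded in $L^2_{-\gamma}$ and $\varphi\in C([0,t];L^2_\gamma)$. By Lemma \ref{dense}, it is therefore enough to check this with $\varphi$ replaced by a fixed solenoidal $\phi\in C_c^\infty(\R^2)$. In that case, $\int\rho u\cdot\phi$ tends to $\int\rho_0u_0\cdot\phi$ as $s\to0$ outside a null set, by the weak formulation. So does $\int\rho v\cdot\phi$, because $v(s)\to u_0$ in $X$. We conclude that
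\begin{equation}\label{dual}
\Bigl|\int_0^t\!\!\int w\cdot F\Bigr|\le\int_0^t\Bigl(\Bigl|\int\rho(w\cdot\na v)\cdot\varphi\Bigr|+\Bigl|\int(\rho-\sigma)\,\dot v\cdot\varphi\Bigr|\Bigr)ds .
\end{equation}

\emph{Conclusion.} Set
$$
K(s)=\Bigl(s^{-\frac12}\|\varphi(s)\|_\gamma^{\frac12}+s^{-\frac14}\|\varphi(s)\|_{H^1_\gamma}^{\frac12}\Bigr)\|\varphi(s)\|_{H^2_\gamma}^{\frac12}.
$$
By \eqref{vsmall} and interpolation, $\|\dot v\|_{L^4_\ul}\le C\e s^{-5/4}$. Lemma \ref{prod} and \eqref{vsmall} then give
$$
\bigl\||\na v||\varphi|\bigr\|_\gamma+s\|\na(\dot v\cdot\varphi)\|_\gamma\le C\e K(s).
$$
In view of \eqref{drho}, the integrand on the right of \eqref{dual} is at most $C\e(\|w(s)\|_{-\gamma}+D)K(s)$.

Let $\tau=2^{-j}t$ with $j\ge1$. By the definition of $D$, the function $\|w(s)\|_{-\gamma}+D$ has norm at most $CD\sqrt\tau$ in $L^2(\tau,2\tau)$. By \eqref{backest},
$$
\|K\|_{L^2(\tau,2\tau)}\le C\Bigl(\tau^{-\frac12}t^{\frac14}+\tau^{-\frac14}(t/\tau)^{\frac18}\Bigr)\tau^{\frac14}(t/\tau)^{\frac18}\le C(t/\tau)^{\frac38}.
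$$
Summing over $j$ and taking the supremum over $F$, we find
$$
\|w\|_{L^2(0,t;L^2_{-\gamma})}\le C\e D\sqrt t\sum_{j\ge1}2^{-\frac j8}.
$$
Thus $D\le C\e D$, with $C$ depending only on $m,M,\gamma,q$. For $\e$ small this forces $D=0$. Hence $u=v$ on $(0,t_1)$, and $\rho=\sigma$ there by \eqref{drho}.

Finally, suppose that the two solutions agree on $(0,t_*)$ with $0<t_*<T$. Their restrictions to $[t_*,T]$ are solutions with the data $(\sigma(t_*),v(t_*))$. Take $t_*$ as the new origin of time. The bound \eqref{vsmall} holds on a short interval, because the norms of $v$ appearing in it are bounded near $t_*$. The above argument shows that the solutions agree beyond $t_*$. They therefore agree on $[0,T]$.
\end{proof}

\section{The proof of Theorem \ref{thm2}}

Throughout this section, $m<M$ and $1-\frac2p>\alpha$. The construction starts from the extremal coefficient of \cite{PS}.

\begin{lem}\label{mode}
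There are $\nu\in(0,1-\frac2p)$ and smooth $2\pi$-periodic functions $a$ and $\Psi\not\equiv0$, with $m<a<M$, such that
$$
a(\theta)\na^\perp\psi=\na\Phi\quad\hbox{in }\R^2\setminus\{0\},\qquad\hbox{where}\quad\psi=r^\nu\Psi(\theta),\quad\Phi=-\nu^{-1}r^\nu a(\theta)\Psi'(\theta).
$$
\end{lem}

\begin{proof}
The identity is equivalent to $(a\Psi')'+\nu^2a\Psi=0$. Let $a_*$ be $\pi$-periodic, equal to $m$ on $(-\frac\pi4,\frac\pi4)$ and to $M$ on $(\frac\pi4,\frac{3\pi}4)$. On these two intervals respectively, set
$$
\Psi_*(\theta)=\sin(\alpha\theta)\qquad\hbox{and}\qquad\Psi_*(\theta)=\tan\frac{\alpha\pi}4\,\cos\Bigl(\alpha\Bigl(\theta-\frac\pi2\Bigr)\Bigr).
$$
Extend $\Psi_*$ by $\Psi_*(\theta+\pi)=-\Psi_*(\theta)$. Then $\Psi_*$ is continuous. So is $a_*\Psi_*'$, because $\tan^2(\alpha\pi/4)=m/M$. An integration by parts gives $\int a_*\Psi_*'^2=\alpha^2\int a_*\Psi_*^2$.

Choose a smooth $\pi$-periodic function $a$ with values in $(m,M)$, so close to $a_*$ in $L^1$ that
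$$
\int a\Psi_*'^2<\Bigl(1-\frac2p\Bigr)^2\int a\Psi_*^2 .
$$
By symmetry, $\int a\Psi_*=0$. Let $\nu^2$ be the first positive eigenvalue of the $2\pi$-periodic problem $-(a\Psi')'=\nu^2a\Psi$, and let $\Psi$ be an eigenfunction. The Rayleigh principle gives $\nu<1-\frac2p$.
\end{proof}

Let $\chi=1-\eta(2\,\cdot)$, $\eta_n=\eta(\cdot/n)$ and $\bar\rho=\frac12(m+M)$. For $n\ge2$, define
\begin{gather*}
\rho_0=\chi a+(1-\chi)\bar\rho,\qquad\rho_0^n=\eta_{2n}\rho_0+(1-\eta_{2n})\bar\rho,\\
U=\na^\perp(\chi\psi),\qquad U^n=\na^\perp(\eta_n\chi\psi),\qquad\Phi^n=\eta_n\chi\Phi .
\end{gather*}
From now on, constants may depend on $a$ and $\Psi$, but not on $n$. There is $d>0$ such that $m+d\le\rho_0^n\le M-d$. Moreover,
\begin{equation}\label{decay}
|\na\rho_0^n|\le C\jb x^{-1},\qquad|\na^jU^n|+|\na^{j+1}\Phi^n|\le C\jb x^{\nu-1-j}\quad(0\le j\le2).
\end{equation}
Since $0<\nu<1-\frac2p$, we have $U\in L^p\setminus L^2$. By Lemma \ref{mode},
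\begin{equation}\label{J}
\rho_0^nU^n=\na\Phi^n+H+J^n .
\end{equation}
Here $H=\rho_0U-\na(\chi\Phi)$ is smooth and supported in $\{|x|\le1\}$. The field $J^n$ is smooth, supported in $\{n\le|x|\le2n\}$, and satisfies
\begin{equation}\label{Jsmall}
\|J^n\|_{L^p}\le Cn^{\nu-1+\frac2p}\longrightarrow0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}]
We supply the small and distant momentum $J^n$ first through the initial data, and then through a force.

\smallskip\noindent{\bf Step 1.} Norm inflation.

\smallskip
Let $V^n$ be the orthogonal projection of $H/\rho_0^n$ onto the solenoidal fields in $L^2(\rho_0^n\,dx)$. Then $\|V^n\|_{L^2}\le C$. By \eqref{J},
\begin{equation}\label{proj}
\int J^n\cdot\phi=\int\rho_0^n(U^n-V^n)\cdot\phi\qquad\hbox{for all solenoidal }\phi\in L^2 .
\end{equation}
As $U\notin L^2$, there is a ball $B$ such that $\|U^n-V^n\|_{L^2(B)}\ge2$ for all large $n$.

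Given $\e>0$, use \eqref{Jsmall} to fix such an $n$ for which $J=\e^{-1}J^n$ satisfies $\frac4d\|J\|_{L^p}<\e$. For $k\ge1$, set
\begin{align*}
\rho_{0,k}&=\rho_0^n+\frac d2\,\eta_{2n}\,(\cos kx_1+\cos kx_2),\\
u_{0,k}&=\frac4{dk}\na^\perp\bigl(J_2\sin kx_1-J_1\sin kx_2\bigr)=\frac4d\bigl(J_1\cos kx_2,\ J_2\cos kx_1\bigr)+O(k^{-1}).
\end{align*}
These data are smooth and satisfy \eqref{mM}. The fields $u_{0,k}$ are solenoidal and supported in a fixed compact set, and $\|u_{0,k}\|_{L^p}\le\e$ for large $k$. As $k\to\infty$, we have the weak convergences
$$
\rho_{0,k}\rightharpoonup\rho_0^n,\qquad\rho_{0,k}u_{0,k}\rightharpoonup J .
$$

Let $(\rho_k,u_k)$ be the corresponding smooth solutions. The energy identity bounds $u_k$ in $L^\infty(0,1;L^2)\cap L^4(0,1;L^4)$. Proposition \ref{MR}, with $\beta=0$ and $q=4$, then bounds $tu_k$ in $E_0(0,1)$. Along a subsequence, $\rho_k$ converges weakly-$*$ to some $\rho$, and $u_k$ converges to some $u$ in $C_{loc}((0,1];L^2_{loc})$ and in $L^2(0,1;L^2_{loc})$.

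By \eqref{proj}, the limit is a solution in the sense of Definition \ref{def} with the data $(\rho_0^n,\e^{-1}(U^n-V^n))$. Theorem \ref{thm1} shows that $u(t)\to\e^{-1}(U^n-V^n)$ in $L^2(B)$ as $t\to0$. Hence $\|u(t)\|_{L^2(B)}>\e^{-1}$ for some $t<\e$. The same inequality holds for $u_k(t)$ when $k$ is large in the subsequence. This proves (i).

\smallskip\noindent{\bf Step 2.} Non-uniqueness.

\smallskip
Let $(\rho^n,u^n,\na\Pi^n)$ be the smooth solution on $[0,T)$ with data $(\rho_0^n,0)$ and with the force $\rho^nc'(t)J^n/\rho_0^n$ in the momentum equation. Put $w^n=u^n-cU^n$, so that $w^n(0)=0$. By \eqref{J},
$$
\rho^n(\pa_tw^n+u^n\cdot\na w^n)-\Delta w^n+\na(\Pi^n+c'\Phi^n)=F^n,
$$
where
$$
F^n=-c'\,\frac{\rho^n-\rho_0^n}{\rho_0^n}\,\na\Phi^n-c'\,\frac{\rho^n}{\rho_0^n}\,H-c\,\rho^nu^n\cdot\na U^n+c\,\Delta U^n .
$$
Since the densities are bounded, \eqref{decay} gives
$$
\bigl|(\pa_t+u^n\cdot\na)\bigl(\jb x^{\nu-1}(\rho^n-\rho_0^n)\bigr)\bigr|\le C\jb x^{\nu-2}|u^n| .
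$$
Consequently $\|\rho^n(t)-\rho_0^n\|_{\nu-1}\le C\int_0^t\|u^n\|_{\nu-2}\,ds$, and
\begin{equation}\label{Fn}
\|F^n(t)\|_{L^2}\le C|c'(t)|\Bigl(1+\int_0^t\|u^n\|_{\nu-2}\,ds\Bigr)+C|c(t)|\bigl(1+\|u^n(t)\|_{\nu-2}\bigr).
\end{equation}
Because $\nu<1$, we have $\jb x^{2\nu-3}\in L^2$. Hence $\|u^n\|_{\nu-2}\le C|c|+\|w^n\|_{L^2}$. The energy estimate reads
\begin{equation}\label{wn}
\|w^n(t)\|_{L^2}+\|\na w^n\|_{L^2(0,t;L^2)}\le C\int_0^t\|F^n\|_{L^2}\,ds .
\end{equation}

Let $T'<T$. By Gronwall's lemma, $w^n$ is bounded in the energy space on $(0,T')$, and $F^n$ is bounded in $L^\infty(0,T';L^2)$. In particular, $u^n$ is bounded in $L^4(0,T';L^4_\ul)$. Proposition \ref{MR} with $\beta=0$, applied on successive intervals, bounds $w^n$ in $E_0(0,T')$ and $\na(\Pi^n+c'\Phi^n)$ in $L^2(0,T';L^2)$.

Extract a subsequence such that $\rho^n$ converges weakly-$*$ to some $\rho$, and $w^n\to w$ in $C([0,T'];L^2_{loc})$ for every $T'<T$. The force vanishes on any given compact set when $n$ is large. Hence $\rho$ and $u=cU+w$ solve the unforced system \eqref{INS} with data $(\rho_0,0)$. We have $w\in E_0(0,T')\subset C([0,T'];H^1)$ and $\na(\Pi+c'\chi\Phi)\in L^2(0,T';L^2)$, which gives the stated regularity. Since $U\notin L^2$, the function $c$ is determined by $u$.

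\smallskip\noindent{\bf Step 3.} Blow-up.

\smallskip
Let $T<\infty$, and let $c$ increase to $+\infty$. Suppose that $\|u(t)\|_{L^p}$ is bounded on $[0,T)$. By H\"older's inequality, so is $\|u(t)\|_{\nu-2}$.

The local convergence of $w^n$, its bound in $L^2$, and \eqref{decay} imply that $u^n\to u$ in $C([0,T'];L^2_{\nu-2})$. We may therefore pass to the limit in the inequality obtained by inserting \eqref{Fn} into \eqref{wn}. As $c$ is increasing, this gives $\|w(t)\|_{L^2}\le C_1c(t)$ on $[0,T)$ for some constant $C_1>0$.

Choose a ball $B'$ with $\|U\|_{L^2(B')}\ge2C_1$. Then $\|u(t)\|_{L^2(B')}\ge C_1c(t)\to\infty$. This contradicts the bound in $L^p$, and proves (ii).
\end{proof}

\appendix
\section{Classical results and weighted inequalities}

We have used the following four known results.

\smallskip\noindent{\bf(A1)} \emph{Smooth solutions} (see \cite{D04}). Let $H^\infty=\bigcap_kH^k(\R^2)$. Assume that $\rho_0$ satisfies \eqref{mM} and that $\rho_0-\bar\rho\in H^\infty$ for a constant $\bar\rho$. Let $u_0\in H^\infty$ be solenoidal, and let $f\in C^\infty([0,T];H^\infty)$ with $T<\infty$ arbitrary. Then \eqref{INS}, with the force $\rho f$ in the momentum equation, has a unique solution such that $\rho-\bar\rho$, $u$ and $\na\Pi$ belong to $C^\infty([0,T];H^\infty)$. It satisfies $m\le\rho\le M$.

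\smallskip\noindent{\bf(A2)} \emph{Weighted singular integrals} (see \cite[Chapter V]{St}). Let $|\beta|<1$ and $0\le r_0<r_1\le\infty$. The weights $\min(\max(|x|,r_0),r_1)^{2\beta}$ belong to the Muckenhoupt class $A_2$, with constants depending only on $\beta$. Consequently, $\PP$ and $\na^2\Delta^{-1}$ are bounded on the corresponding weighted $L^2$ spaces, uniformly in $r_0$ and $r_1$. In particular, they are bounded on $L^2_\beta$.

\smallskip\noindent{\bf(A3)} \emph{Interior Stokes estimate} (see \cite[Chapter IV]{Ga}). If $-\Delta v+\na P=h$ and $\dv v=0$ in the ball $B_2$, then
$$
\|v\|_{W^{1,\infty}(B_1)}\le C\bigl(\|h\|_{L^4(B_2)}+\|v\|_{H^1(B_2)}\bigr).
$$

\smallskip\noindent{\bf(A4)} \emph{Isoperimetric inequality in a normed plane} (see \cite{Bu}). Let $N$ be a norm on $\R^2$ whose dual unit ball has area $S$. Every closed $H^1$ curve $\Gamma=(\Gamma_1,\Gamma_2)$ satisfies
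$$
\Bigl|\int\Gamma_2\,\Gamma_1'\,d\theta\Bigr|\le\frac1{4S}\Bigl(\int N(\Gamma')\,d\theta\Bigr)^2 .
$$
The classical statement concerns simple curves. A closed polygon in general position splits into simple loops, whose signed areas and lengths add. The general case follows by approximation in $H^1$.

\smallskip
We end with two elementary lemmas.

\begin{lem}\label{prod}
Let $W>0$ satisfy $|\na W|\le C_0W$, and let $q\in(2,\infty]$. With $C$ depending only on $C_0$ and $q$,
\begin{align}
\|bh\|_W&\le C\|b\|_{L^q_\ul}\|h\|_W^{1-\frac2q}\|(h,\na h)\|_W^{\frac2q},\label{prod1}\\
\|bh\|_W&\le C\|b\|_{L^2_\ul}\|h\|_W^{\frac12}\|(h,\na h,\na^2h)\|_W^{\frac12}.\label{prod2}
\end{align}
\end{lem}

\begin{proof}
On each square of the unit lattice, $W$ is comparable to a constant. On that square, use H\"older's inequality, followed by the Gagliardo-Nirenberg inequality for \eqref{prod1} or by Agmon's inequality for \eqref{prod2}. Then sum over the squares by H\"older's inequality for series.
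\end{proof}

\begin{lem}\label{dense}
Let $\beta\in\R$. Smooth, compactly supported, solenoidal fields are dense among the solenoidal fields of $L^2_\beta$. Every element of $E_\beta(0,T)$ vanishing near $0$ and $T$ is a limit in $E_\beta(0,T)$ of solenoidal fields in $C_c^\infty((0,T)\times\R^2)$, whose time supports lie in a fixed compact subset of $(0,T)$. If $w\in L^2_{-\beta}$ is solenoidal and $\na P\in L^2_\beta$, then $\int w\cdot\na P=0$.
\end{lem}

\begin{proof}
Write the field as $\na^\perp\psi$, and let $\psi_n$ be the mean of $\psi$ over the annulus $\{n<|x|<2n\}$. On this annulus the weight is comparable to a constant. By Poincar\'e's inequality, the fields $\na^\perp\bigl(\eta(\cdot/n)(\psi-\psi_n)\bigr)$ converge to $\na^\perp\psi$ in each of the norms concerned. Mollification gives the first two assertions. The third follows by applying the first to $w$.
\end{proof}

\end{document}
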